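# The exact minimax error of pure-DP query release, and the square-root rate for adaptive queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constants, the minimax error of releasing $k$ statistical queries on a universe of size $N$ under pure differential privacy. The result covers every relation between $k$, $N$ and $\varepsilon n$, every $\ell_p$ error and every failure probability, and a polynomial-time mechanism attains it. We also answer adaptively chosen queries online with error $O(\sqrt{\log N\log k/(\varepsilon n)})$, improving the known cube-root rate. Finally, we show that packing lower bounds are tight up to logarithmic factors in $\varepsilon n$, for every workload and every norm.

## 1. Introduction

A workload is a matrix $A\in[-1,1]^{k\times N}$ with rows $a_1,\dots,a_k$. A dataset of $n$ records from $[N]$ is represented by its empirical distribution $h$, so the true answers are $Ah$. A mechanism is $\varepsilon$-DP if replacing one record changes the probability of every event by a factor of at most $e^\varepsilon$. We measure error in the normalized norms
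$$|u|_p=\Big(\frac1k\sum_q|u_q|^p\Big)^{1/p},\qquad |u|_\infty=\max_q|u_q|.$$

Throughout, $N\ge2$, $0<\varepsilon\le1$, and
$$m=\varepsilon n\ge1.$$
Logarithms are natural, and $\lesssim$ and $O(\cdot)$ hide universal constants. Running times count real arithmetic operations, elementary functions, and samples from standard one-dimensional distributions.

### Previous results

**Average error.** Nikolov [1, Theorem 1] achieved, in polynomial time,
$$\mathbb E|y-Ah|_2\lesssim\min\Big\{\frac km,\ \frac{\sqrt{k\log N}}m,\ \sqrt{\frac{\log N}m}\Big\}.$$

**Maximum error.** Fitzsimons [2] proved the conjecture of Nikolov and Ullman [3] that expected error $O(\sqrt{\log N\log(2k)/m})$ is achievable. Zou [4] gave a polynomial-time mechanism with error $O(\sqrt{\log(2N/\beta)\log(2k)/m})$ and failure probability $\beta$. The other known bounds are:

- $O(k/m)$ [5, 6];
- $\sqrt{k\log N}\,\mathrm{polylog}(k)/m$, by boosting [7, 1];
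- $O(\sqrt{N\log(2k)}/m)$, from a noisy histogram.

**Lower bounds.** Packing bounds [5, 8, 9, 1] match these upper bounds in parts of the parameter range.

**Adaptive queries.** The mechanisms of [1, 2, 4] need the whole workload in advance. To my knowledge, the best pure-DP bound for many online queries was $O((\log N\log k/m)^{1/3})$, from private multiplicative weights [10, 9].

### New results

Put
$$r=\min\{m,k,N\},\qquad L_N=\log\frac{eN}r,\qquad L_k=\log\frac{ek}r,$$
$$R_p=\frac1m\min\Big\{r,\ \sqrt{r\,L_N\min\{p,L_k\}}\Big\},\qquad R_{p,\beta}=\min\Big\{1,\ R_p+\frac{\log(1/\beta)}m\Big\}.$$

**Theorem 1 (exact minimax error).** There are universal constants $c,C>0$ such that the following holds for all $k,N,n,\varepsilon$ as above and all $p\in[1,\infty]$.

(a) Every workload has an $\varepsilon$-DP mechanism with expected running time $O(rkN)$ whose output $y$ satisfies, on every dataset,
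$$\mathbb E|y-Ah|_p\le CR_p,\qquad \Pr\big[|y-Ah|_p>CR_{p,\beta}\big]\le\beta\quad\text{for all }\beta\in(0,\tfrac14].$$

(b) For every $\beta\in(0,\frac14]$ there is a workload on which every $\varepsilon$-DP mechanism has $\Pr[|y-Ah|_p\ge cR_{p,\beta}]>\beta$ for some dataset.

In particular, the minimax expected error is $\Theta(R_p)$.

For $p=\infty$ the comparison is as follows, with every entry capped at $r/m$.

| Regime | Previous upper bound | Optimal error |
|---|---|---|
| $m\le k,N$ | $\sqrt{\log N\log(2k)/m}$ | $\sqrt{\log(eN/m)\log(ek/m)/m}$ |
| $k\le m,N$ | $\sqrt{k\log N}\,\mathrm{polylog}(k)/m$ | $\sqrt{k\log(eN/k)}/m$ |
| $N\le m,k$ | $\sqrt{N\log(2k)}/m$ | $\sqrt{N\log(ek/N)}/m$ |

In the second regime, maximum error is therefore no harder than average error. In the first regime, the rate of [2, 4] was already optimal when $k,N\ge m^{1+\Omega(1)}$, but it is not optimal in general. For example, take $k=N\approx m\log m$. Every maximum-error bound listed above is $\Omega(\log m/\sqrt m)$, while the optimum is $\Theta(\log\log m/\sqrt m)$. In the same example, Nikolov's average error $\sqrt{\log m/m}$ improves to $\sqrt{\log\log m/m}$.

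**Theorem 2 (adaptive queries).** Let $\beta\in(0,\frac14]$. There is an interactive $\varepsilon$-DP mechanism that answers $k$ adaptively chosen queries $a_q\in[-1,1]^N$, each before seeing the next, in total time $O(kN)$. For every dataset and every analyst, with probability at least $1-\beta$,
$$\max_q|y_q-\langle a_q,h\rangle|\lesssim\frac{\sqrt{\min\{k,m\}\log N\log(k/\beta)}+\log(1/\beta)}m.$$

This improves the exponent of $1/m$ from $1/3$ to $1/2$. By Theorem 1(b), the bound (capped at 1) is optimal for constant $\beta$ when $k,N\ge m^{1+\Omega(1)}$.

Theorem 3, in Section 6, treats individual workloads and arbitrary norms.

### Methods and credit

Theorems 1 and 2 use Zou's principle [4]: a sparse perturbation of the input turns a curvature bound on the log-likelihood into pure privacy. Zou's perturbation vanishes with high probability, which costs a full $\log N$. We prove a lattice version with adjustable density, and analyze our mechanisms with the perturbation present.

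We combine this with selection-only multiplicative weights [2, 4], a privately chosen starting distribution, and a procedure that repeatedly halves the number of inaccurate answers. Correcting answers to avoid a union bound goes back to [6, 11], in the approximate-DP setting. For Theorem 2, the key step is a threshold test whose curvature does not grow with the number of queries it passes.

## 2. Smoothing with adjustable density

Say that a mechanism $M$ has **cost** $\kappa$ if
$$\Pr[M(h)\in S]\le e^{\kappa\|h-h'\|_1}\Pr[M(h')\in S]$$
for all distributions $h,h'$ and all events $S$. Here $\|\cdot\|_1$ is the unnormalized norm. Costs add under adaptive composition and do not increase under post-processing. Cost $m/2$ implies $\varepsilon$-DP.

Suppose $M$ is defined on all inputs $v\in\mathbb R^N$, and its transcript $\omega$ has a positive smooth-in-$v$ density $P_v(\omega)$ with respect to a fixed measure. Say that $M$ has **curvature at most $H$** if
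$$\partial_{v_i}^2\log P_v(\omega)\ge-H\qquad\text{for all }v,i,\omega.$$
Curvatures add over adaptive steps, because a fixed transcript fixes every adaptive choice. We use two facts.

* **(G)** Releasing $\langle a,v\rangle+\sigma g$, with $a\in[-1,1]^N$ and $g$ standard normal, has curvature at most $\sigma^{-2}$.
* **(E)** If finitely many affine functions $f_j$ satisfy $|\partial_if_j|\le\eta$, then $0\le\partial_i^2\log\sum_je^{f_j}\le\eta^2$. Indeed, this derivative is the variance of $\partial_if_j$ under weights proportional to $e^{f_j}$.

**Lemma 1.** Let $s\in[1,N]$ and $\kappa>0$. Put
$$L=\log(eN/s),\qquad\gamma=2L/\kappa,\qquad\sigma=\sqrt{sL}/\kappa.$$
Let $\xi=\gamma z$, where $z_1,\dots,z_N$ are independent integers with $\Pr[z_i=l]\propto e^{-4L|l|}$.

(a) If $M$ has curvature at most $H$, then $h\mapsto M(h+\xi)$ has cost $2\kappa+HL/\kappa$.

(b) For $a\in[-1,1]^N$ and $|\theta|\le\kappa$, we have $\mathbb Ee^{\theta\langle a,\xi\rangle}\le e^{2\theta^2\sigma^2}$.

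(c) If $s=1$, then $\mathbb Ee^{\kappa\|\xi\|_1}\le2$.

*Proof.* (a) Fix an event $S$, a vector $v$ and a standard basis vector $\mathbf e_i$. Let $f(t)=\Pr[M(v+t\mathbf e_i+\xi)\in S]$.

For each $z$ and $\omega$, the function $t\mapsto e^{Ht^2/2}P_{v+t\mathbf e_i+\gamma z}(\omega)$ is log-convex. By Hölder's inequality, so is the mixture $e^{Ht^2/2}f(t)$. Shifting $z_i$ by one shows that $f(\pm\gamma)\le e^{4L}f(0)$. Interpolating between $0$ and $\pm\gamma$ gives, for $|t|\le\gamma$,
$$f(t)\le f(0)\exp\Big(\frac{|t|}\gamma\Big(4L+\frac{H\gamma^2}2\Big)\Big)=f(0)\,e^{|t|(2\kappa+HL/\kappa)}.$$
Since $v$ is arbitrary, we can chain this inequality along coordinate steps from $h'$ to $h$.

(b) Let $x=\theta\gamma a_i$, so that $|x|\le2L$. Symmetry and the inequality $\cosh y-1\le y^2e^{|y|}/2$ give
$$\mathbb Ee^{xz_i}\le1+x^2\sum_{l\ge1}l^2e^{-2Ll}\le1+2x^2e^{-2L},$$
where the last step uses $L\ge1$. Since $sL\le N$,
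$$\log\mathbb Ee^{\theta\langle a,\xi\rangle}\le2N\theta^2\gamma^2e^{-2L}=\frac8{e^2}\,\theta^2\sigma^2\,\frac{sL}N\le2\theta^2\sigma^2.$$

(c) The expectation is at most $(1+2\sum_{l\ge1}e^{-2Ll})^N\le\exp(4Ne^{-2L})\le2$. ∎

Each application of Lemma 1 uses a fresh $\xi$, which is never released.

We also use the multiplicative update $\mu'(i)\propto\mu(i)e^{\alpha c(i)}$, where $c\in[-1,1]^N$ and $\alpha>0$. Hoeffding's lemma gives
$$\mathrm{KL}(h\|\mu)-\mathrm{KL}(h\|\mu')=\alpha\langle c,h\rangle-\log\sum_i\mu(i)e^{\alpha c(i)}\ \ge\ \alpha\langle c,h-\mu\rangle-\frac{\alpha^2}2.\tag{1}$$

## 3. Proof of Theorem 1(a)

In Sections 3.1–3.3 we construct, for every real $m\ge1$, a mechanism of cost $O(m)$ and expected error $O(R_p)$. Section 3.4 adjusts the constants and proves the tail bound. Write $b=\min\{p,L_k\}\ge1$.

### 3.1 The case $L_Nb>r$

Here $R_p=r/m$, and standard mechanisms of cost at most $m$ suffice.

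* If $r=m$, output zero.
* If $r=N$, output $A(h+Z)$, where the $Z_i$ are independent Laplace variables of scale $1/m$. Then $\mathbb E|AZ|_\infty\le N/m$.
* If $r=k$, add to $Ah$ noise with density proportional to $e^{-m|z|_\infty}$ [5, 6]. Its expected maximum norm is $k/m$. It can be sampled as a uniform point of $[-1,1]^k$ times a Gamma variable of shape $k+1$ and scale $1/m$.

In Sections 3.2 and 3.3, assume $L_Nb\le r$.

### 3.2 Optimal error in $\ell_b$

Set
$$\sigma=\frac{\sqrt{rL_N}}m,\qquad\alpha=\sigma\sqrt b=R_p,\qquad\eta=\frac{\sqrt b}\sigma=\frac b\alpha.$$
Since $b\le r$, we have $\eta\le m$.

**Lemma 2.** There is a mechanism of cost at most $5m$ and running time $O(rkN)$ with $\mathbb E|y-Ah|_b\le9\alpha$.

*Proof.* Define the nonnegative, even, convex function
$$\Phi(u)=\frac1\eta\log\Big(\frac1k\sum_q\cosh(\eta u_q)\Big).$$
Since $x_+^b\le(b/e)^be^x$ for all real $x$,
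$$\frac1k\sum_q\big(\eta|u_q|-\eta\Phi(u)\big)_+^b\le2(b/e)^b\le b^b.$$
The triangle inequality now gives
$$|u|_b\le\Phi(u)+b/\eta=\Phi(u)+\alpha.\tag{2}$$

Take $\xi$ from Lemma 1 with $s=r$ and $\kappa=m$. By Jensen's inequality and Lemma 1(b),
$$\mathbb E\,\Phi(A\xi)\le2b/\eta=2\alpha.\tag{3}$$

**Case $r=k$.** Output $y=A(h+\xi)+\sigma g$, with $g$ a standard Gaussian vector. By (G), the curvature is at most $k/\sigma^2=m^2/L_N$, so the cost is $3m$. Each coordinate of $u=y-Ah$ satisfies $\mathbb E\cosh(\eta u_q)\le e^{5b/2}$. Thus $\mathbb E\Phi(u)\le5\alpha/2$, and (2) applies.

**Case $r=N$.** Output $A(h+Z)$ with Laplace noise of scale $1/(2m)$, at cost $2m$. Here $L_N=1$, and
$$\mathbb E\cosh(\eta\langle a_q,Z\rangle)\le\big(1-\eta^2/(4m^2)\big)^{-N}\le e^{N\eta^2/(2m^2)}=e^{b/2}.$$
Again Jensen's inequality and (2) apply.

**Case $r=m$.** We first choose a starting distribution. At cost $m$, release $h+Z$ with Laplace noise of scale $1/m$. Put
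$$w_i=|h_i+Z_i|+1/m,\qquad\mu_1=w/\|w\|_1.$$
Then $h_i/w_i\le1+m|Z_i|$ and $\mathbb E\|w\|_1\le1+2N/m$. By Jensen's inequality,
$$\mathbb E\,\mathrm{KL}(h\|\mu_1)\le\log2+\log(1+2N/m)\le2L_N.\tag{4}$$

Next run $T=\lceil m/b\rceil\le2m/b$ rounds on the input $v=h+\xi$. In round $t$:

1. Sample $c_t$ from the list $\pm a_1,\dots,\pm a_k$, with probability proportional to $e^{\eta\langle c_t,v-\mu_t\rangle}$.
2. Set $\mu_{t+1}(i)\propto\mu_t(i)e^{\alpha c_t(i)}$.

Output $A\bar\mu$, where $\bar\mu=\frac1T\sum_{t=1}^T\mu_t$.

For fixed $\mu_1$, fact (E) shows that the transcript $(c_t)$ has curvature at most $T\eta^2\le2m^2/L_N$. The rounds therefore cost $4m$.

For accuracy, let $F(x)=\Phi(Ax)$ and $d_t=h-\mu_t$. Conditionally on $\xi$ and the past, the mean of $c_t$ is $\nabla F(d_t+\xi)$. Convexity and evenness give
$$2F(d_t/2)\le F(d_t+\xi)+F(\xi)\le2F(\xi)+\langle\nabla F(d_t+\xi),d_t\rangle.$$
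Summing (1) over the rounds and using (4),
$$\frac1T\sum_t\mathbb E\langle c_t,d_t\rangle\le\frac{2L_N}{\alpha T}+\frac\alpha2\le\frac{5\alpha}2.$$
Together with (3) and convexity, this yields $2\,\mathbb EF((h-\bar\mu)/2)\le13\alpha/2$. Applying (2) to $A(h-\bar\mu)/2$ gives $\mathbb E|A(h-\bar\mu)|_b\le9\alpha$. ∎

This settles the expected error when $p\le L_k$.

### 3.3 Repairing the largest errors

Let $u_j^*$ denote the $j$-th largest of $|u_1|,\dots,|u_k|$, with $u^*_j=0$ for $j>k$. The next lemma halves the number of exceptional coordinates. The previous error appears with coefficient exactly one, which lets us iterate.

**Lemma 3.** Let $1\le s\le\min\{k,N\}$ be an integer, let $\kappa>0$, and let $y\in\mathbb R^k$ be public. There is a mechanism of cost $8\kappa$ and running time $O(kN)$ whose output $y'$ satisfies
$$\mathbb E\,(y'-Ah)^*_s\le(y-Ah)^*_{2s}+O\Big(\frac{\sqrt{s\log(eN/s)}}\kappa\,\log\frac{ek}s\Big).$$

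*Proof.* Take $L,\sigma,\xi$ from Lemma 1 with parameters $s,\kappa$. On input $v=h+\xi$, sample $T=\min\{3s,k\}$ indices sequentially without replacement, using the weights
$$w_q=2\cosh\frac{\langle a_q,v\rangle-y_q}\sigma.$$
For each selected $q$, set $y'_q=\langle a_q,v\rangle+\sigma g_q$, where $g$ is a standard Gaussian vector. Leave the other answers unchanged.

*Privacy.* The log-probability of one selection is $\log w_q-\log\sum_{j\text{ remaining}}w_j$. By (E), the first term is convex, and the second contributes curvature at most $\sigma^{-2}$. Including the Gaussian measurements, the total curvature is at most $2T/\sigma^2\le6\kappa^2/L$. Lemma 1 gives cost $8\kappa$.

*Accuracy.* Weighted sampling without replacement can be realized by ordering the numbers $E_q/w_q$ increasingly, where the $E_q$ are independent standard exponentials. Equivalently, we select the $T$ largest values of $U_q=\sigma(\log w_q-\log E_q)$. Let $u=y-Ah$, $u'=y'-Ah$, and
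$$W_q=|\langle a_q,\xi\rangle|+\sigma\big(1+|\log E_q|+|g_q|\big).$$
Since $|x|\le\log(2\cosh x)\le|x|+1$, we have $\big|U_q-|u_q|\big|\le W_q$.

If $q$ is selected, then $|u'_q|\le W_q$.

If $q$ is not selected, then $T=3s$. At most $2s-1$ indices $j$ have $|u_j|>u^*_{2s}$, and at most $s-1$ have $W_j>W_s^*$. So some selected $j$ has neither property, and
$$|u'_q|=|u_q|\le U_q+W_q\le U_j+W_q\le u^*_{2s}+W^*_s+W_q.$$

The last bound therefore holds for every $q$. Hence $(u')^*_s\le u^*_{2s}+2W^*_s$.

Since $1/(2\sigma)\le\kappa$, Lemma 1(b) and independence give $\mathbb Ee^{W_q/(2\sigma)}\le C_1$ for a universal constant $C_1$. Here we use $\mathbb Ee^{|\log E_q|/2}\le\Gamma(1/2)+\Gamma(3/2)$. Finally, $s\,e^{W_s^*/(2\sigma)}\le\sum_qe^{W_q/(2\sigma)}$, so Jensen's inequality gives $\mathbb EW^*_s\le2\sigma\log(C_1k/s)$. ∎

Now let $p>L_k$, so that $b=L_k$. It suffices to achieve expected maximum error $O(\alpha)$. Start from Lemma 2, and call its error vector $u$. For every integer $j\ge r/L_k^2$,
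$$u^*_j\le(k/j)^{1/b}|u|_b\le(kL_k^2/r)^{1/L_k}|u|_b\le e^3|u|_b.\tag{5}$$
If $r\le L_k^2$, take $j=1$ and we are done.

Otherwise let $s_0$ be the largest power of two not exceeding $r/L_k^2$. By (5), $\mathbb Eu^*_{2s_0}\lesssim\alpha$. Apply Lemma 3 successively with
$$s_j=2^{-j}s_0,\qquad\kappa_j=2^{-j/4}m,\qquad j=0,1,\dots,\log_2s_0.$$
The total cost is $O(m)$. Since $s_0>r/(2L_k^2)$,
$$\log\frac{ek}{s_j}\lesssim(1+j)L_k,\qquad\log\frac{eN}{s_j}\lesssim(1+j)L_NL_k.$$
Step $j$ therefore adds expected error at most a constant times
$$\frac{2^{j/4}}m\sqrt{\frac{2^{-j}r}{L_k^2}(1+j)L_NL_k}\ \,(1+j)L_k=2^{-j/4}(1+j)^{3/2}\alpha.$$
These terms sum to $O(\alpha)$. The last step has $s_j=1$, so it bounds the maximum error. The total running time is $O(rkN)$.

### 3.4 Constants and tails

Run the construction with $m/C_0$ in place of $m$, where the constant $C_0$ is large enough to make the cost at most $m/8$. This changes $r$, $L_N$, $L_k$ and $R_p$ by at most constant factors. If $m<C_0$, output zero instead, which suffices because $R_p\ge1/m$. We obtain an $(\varepsilon/4)$-DP mechanism $M_0$ with expected error at most a known number $\alpha_0=O(R_p)$.

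For the tail bound we use rejection, as in private selection [12]. Repeatedly draw $y\sim M_0(h)$, accept it with probability
$$\phi_h(y)=\exp\Big(-\frac m8\big(|y-Ah|_p-2\alpha_0\big)_+\Big),$$
and release only the first accepted vector. The output lies in a set $S$ with probability
$$\frac{\mathbb E[\phi_h(y)\mathbf 1_S(y)]}{\mathbb E[\phi_h(y)]},\qquad y\sim M_0(h).$$
Replacing a record changes $|y-Ah|_p$ by at most $2/n$, and hence changes $\phi_h$ by a factor of at most $e^{\varepsilon/4}$. The numerator and denominator each change by a factor of at most $e^{\varepsilon/2}$. So the output is $\varepsilon$-DP.

By Markov's inequality, the denominator is at least $1/2$. Thus the expected number of trials is at most two, and the output satisfies
$$\Pr[|y-Ah|_p>2\alpha_0+x]\le2e^{-mx/8}\qquad(x\ge0).$$
Clipping the output to $[-1,1]^k$ does not increase the error, and bounds it by 2. Both assertions of Theorem 1(a) follow. ∎

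## 4. Proof of Theorem 1(b)

We use the packing method [5, 8, 9]. It suffices to prove lower bounds of order $\min\{1,\log(1/\beta)/m\}$ and $R_p$ separately, and then take the workload giving the larger one.

**Two datasets.** Let every row of $A$ be $(1,-1,\dots,-1)$. Put $\lambda=\log\frac{1-\beta}\beta>1$ and $t=\min\{n,\lceil\lambda/\varepsilon\rceil-1\}$. There are two datasets that differ in $t$ records and whose answers are at distance $2t/n$. If the error were below $t/n$ with probability at least $1-\beta$ on both, group privacy would give $1-\beta\le e^{\varepsilon t}\beta$. This contradicts $\varepsilon t<\lambda$. Moreover,
$$t/n\gtrsim\min\{1,\log(1/\beta)/m\}.$$
Since $R_p\le r/m$, this also gives the bound $\Omega(R_p)$ when $r<4e^{16}$. Assume from now on that $r\ge4e^{16}$.

**A code.** Put
$$j=e^{-16}r\ge4,\qquad\Lambda=\log(N/j)\ge16,\qquad s=\lceil4j/\Lambda\rceil\le j/2.$$
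Choose $s$ disjoint blocks in $[N]$, each of size $B=\lfloor N/s\rfloor\ge e^\Lambda$. A word picks one element from each block.

At most $2^sB^{s/2}$ words lie within Hamming distance $s/2$ of a given word. Greedy selection therefore gives a code with distance at least $s/2$ and size at least $B^{s/2}2^{-s}\ge B^{s/4}\ge e^j$. Keep $\lceil e^j\rceil$ codewords, and identify them with their indicator vectors in $\{0,1\}^N$.

**A workload.** Let $A$ have independent uniform $\pm1$ entries. Put $b=\min\{p,L_k\}$ and $g=\min\{s,\lceil b/3\rceil\}$. For distinct codewords $x,x'$, each coordinate of $A(x-x')$ is a sum of at least $s$ independent signs. Split these signs into $g$ groups, each of size at least $s/(2g)$.

A sum $X$ of $d$ signs has $\mathbb EX^4\le3d^2$. The Paley–Zygmund inequality and symmetry give $\Pr[X\ge\sqrt d/2]\ge3/32>e^{-3}$. Applying this to every group,
$$\Pr\Big[\langle a_q,x-x'\rangle\ge\sqrt{sg/8}\Big]\ge e^{-3g}\ge e^{-b-3}.$$

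The rows are independent, and $ke^{-b-3}\ge e^{-4}r$. By the Chernoff bound, at least $ke^{-b-3}/2$ rows reach this threshold, except with probability $\exp(-e^{-4}r/8)<e^{-3j}$. There are at most $e^{3j}$ pairs of codewords, so some $A$ works for all pairs. Since $b\le p$, this $A$ satisfies
$$|A(x-x')|_p\ge\tfrac12e^{-4}\sqrt{sg/8}\qquad\text{for all distinct codewords }x,x'.$$

**Datasets.** Let $t=\lfloor j/(2\varepsilon s)\rfloor\ge1$, so that $j/(4\varepsilon)\le st\le j/(2\varepsilon)\le n$. For each codeword, form a dataset from $t$ copies of each of its elements and $n-st$ fixed records. The minimum distance $\Delta$ between their answer vectors satisfies
$$\Delta\gtrsim\frac{st}n\sqrt{\frac gs}\gtrsim\frac rm\min\Big\{1,\sqrt{\frac bs}\Big\}\ge R_p.$$
The last step holds because either $s=1$ or $s\le8j/\Lambda\le r/L_N$.

Suppose the error were below $\Delta/2$ with probability at least $3/4$ on each of these datasets. Fix one of them. By group privacy, its output distribution gives mass at least $\frac34e^{-\varepsilon st}\ge\frac34e^{-j/2}$ to each of $\lceil e^j\rceil$ disjoint open balls. The total mass exceeds 1, a contradiction. ∎

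## 5. Adaptive queries: proof of Theorem 2

Interactive privacy means that the whole interaction with any fixed analyst is $\varepsilon$-DP. By conditioning on the analyst's coins, we may assume that the analyst is deterministic. We construct a mechanism of cost at most $6m$ for every real $m>0$. Replacing $m$ by $m/12$ then proves the theorem.

Put $L=\log(eN)$ and $\ell=\log(16k/\beta)$. At the start, draw $\xi$ from Lemma 1 with $s=1$ and $\kappa=m$, and set $v=h+\xi$. By Lemma 1(c),
$$\Pr[\|\xi\|_1>x/m]\le2e^{-x}.\tag{6}$$
This bounds the effect of $\xi$ on all queries simultaneously, including adaptively chosen ones.

### The case $k\le m$

Answer $\langle a_q,v\rangle+\tau g_q$, where $\tau=\sqrt{kL}/m$ and the $g_q$ are independent standard normals. The curvature is at most $m^2/L$, so the cost is $3m$. By (6) and a Gaussian union bound, with probability at least $1-\beta$ all errors are at most $\log(4/\beta)/m+\tau\sqrt{2\ell}$.

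### The case $k>m$

Let $\alpha=\sqrt{L\ell/m}$. If $\alpha\ge1$, answer zero throughout. Otherwise put
$$\eta=\ell/\alpha,\qquad T=\lceil L/\alpha^2\rceil=\lceil m/\ell\rceil.$$
Then $T\le2m/\ell$ and $T\le k$.

The mechanism maintains a distribution $\mu$, initially uniform, and a secret number $S$, initially zero.

> **Test$(c)$.** Compute $w=\exp\big(\eta(\langle c,v-\mu\rangle-4\alpha)\big)$.
>
> With probability $w/(1+S+w)$, the test *fires*: update $\mu(i)\propto\mu(i)e^{\alpha c(i)}$ and reset $S$ to zero.
>
> Otherwise the test *passes*: replace $S$ by $S+w$.

On receiving a query $a$, run Test$(a)$ and then Test$(-a)$, starting over whenever a test fires. When both pass, answer $\langle a,\mu\rangle$. After the $T$-th firing, stop testing and answer all remaining queries, including the current one, from $\mu$. There are at most $2(k+T)\le4k$ tests, each taking time $O(N)$.

This follows the structure of private multiplicative weights [10]. The test is a form of the sparse vector technique with Gumbel noise, which was used for a different purpose in [13].

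**Privacy.** Take the sequence of test outcomes as the transcript. It determines all queries, answers and distributions $\mu$. The set of possible transcripts does not depend on $v$.

Cut the transcript after each firing. This gives at most $T$ epochs. Suppose an epoch has test weights $w_1,\dots,w_t$, and let $S_j=w_1+\dots+w_j$. Test $j$ passes with probability $(1+S_{j-1})/(1+S_j)$. The product telescopes, so the conditional probability of the epoch is
$$\frac1{1+S_t}\quad\text{if all its tests pass},\qquad\frac{w_t}{(1+S_{t-1})(1+S_t)}\quad\text{if its last test fires}.\tag{7}$$

For a fixed transcript, each $\log w_j$ is affine in $v$, with partial derivatives bounded by $\eta$. By (E), each epoch contributes curvature at most $2\eta^2$, regardless of its length. The total curvature is at most $2T\eta^2\le4m^2/L$. Lemma 1 gives cost $6m$.

**Accuracy.** Consider three bad events.

1. $\|\xi\|_1>\alpha$. Since $\ell/m\le\alpha^2\le\alpha$, this has probability at most $2e^{-\ell}$ by (6).
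2. A test with $w\le e^{-\ell}$ fires. This has probability at most $4ke^{-\ell}$.
3. A test with $w\ge e^\ell$ passes. Condition on $\xi$ and on the history before an epoch. The sequence of tests is then fixed for as long as none fires. By (7), the epoch survives its first test of weight at least $e^\ell$ with probability at most $e^{-\ell}$. So this event has probability at most $Te^{-\ell}$.

The total probability is at most $7ke^{-\ell}<\beta$. Suppose none of these events occurs.

Every firing then has $\langle c,v-\mu\rangle>3\alpha$, and hence $\langle c,h-\mu\rangle>2\alpha$. By (1), it decreases $\mathrm{KL}(h\|\mu)$ by more than $\alpha^2$. The divergence starts at no more than $\log N<L$, so there are fewer than $T$ firings.

Consequently every query $a$ is answered after both of its tests pass. This gives $|\langle a,v-\mu\rangle|<5\alpha$, and so $|\langle a,h-\mu\rangle|<6\alpha$. ∎

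## 6. Individual workloads and arbitrary norms

For a given workload and $\ell_2$ error $\alpha$, Nikolov [1, Theorem 4] matched a packing lower bound within a factor $\alpha^{-1}\log^2(1/\alpha)$ in sample complexity. The approximation factors in [7] are polylogarithmic in $k$ and $N$.

We show that, in every norm, packing is tight up to one factor of $\log(2m)$ in the error and one in the privacy parameter. Unlike Theorems 1 and 2, this result makes no efficiency claim.

Fix a real $k\times N$ matrix $A$ and a norm on $\mathbb R^k$ with closed unit ball $\mathcal B$. Define:

- $\delta$, the diameter of the set of columns of $A$;
- $V_t$, the set of sums of $t$ columns of $A/n$, with repetition allowed;
- $\pi$, the least nonnegative number such that, for every $t\in[n]$, every subset of $V_t$ with pairwise distances greater than $\pi$ has at most $2e^{\varepsilon t}$ points.

**Theorem 3.** Every $\varepsilon$-DP mechanism has expected error $\Omega(\pi+\delta/m)$ on some dataset. There is an $O(\varepsilon\log(2m))$-DP mechanism with expected error $O(\pi\log(2m)+\delta/m)$ on every dataset.

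*Proof.* **Lower bound.** The two-dataset argument of Section 4, with $\beta=1/4$ and two columns at distance $\delta$, gives $\Omega(\delta/m)$.

If $\pi>0$, some $V_t$ contains more than $2e^{\varepsilon t}$ points at pairwise distance at least $\pi$. Pad the corresponding datasets with $n-t$ common records. Suppose the expected error is below $\pi/4$ on all of them. By Markov's inequality and group privacy, any one of their output distributions gives mass at least $e^{-\varepsilon t}/2$ to each of more than $2e^{\varepsilon t}$ disjoint open balls. This is impossible.

**Upper bound.** Let $D_t=V_t-V_t$, with $D_0=\{0\}$. These sets are nested, satisfy $D_t+D_1=D_{t+1}$, and lie in $(t\delta/n)\mathcal B$. For $t\le n$, the differences of a maximal $\pi$-separated subset of $V_t$ form a $2\pi$-net $\mathcal N_t\subseteq D_t$ of size at most $4e^{2\varepsilon t}$.

Start with $t_0=n$ and any fixed $y_0\in V_n$. While $t_j\ge1/\varepsilon$, give each $z\in\mathcal N_{t_j}$ the score
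$$d_j(z)=\min\big(\{n\}\cup\{t\ge0:\ Ah-y_j-z\in D_t+2(j+1)\pi\mathcal B\}\big).$$
This is an inverse-sensitivity type score [14]. Sample $z$ with probability proportional to $e^{-8\varepsilon d_j(z)}$, and set
$$y_{j+1}=y_j+z,\qquad t_{j+1}=\lfloor t_j/2\rfloor.$$
The process stops after $J\le1+\log_2m$ rounds. Output $y_J$.

Replacing a record moves $Ah$ by an element of $D_1$, so it changes each score by at most one. Each round is therefore $16\varepsilon$-DP.

Consider the invariant
$$Ah-y_j\in D_{t_j}+2j\pi\mathcal B.$$
It holds for $j=0$. If it holds at $j$, some net point has score zero. The sampled score then exceeds $t_j/2$ with probability at most $4e^{2\varepsilon t_j}e^{-4\varepsilon t_j}=4e^{-2\varepsilon t_j}$. Otherwise the invariant holds at $j+1$.

If the invariant never fails, the error is at most $2J\pi+\delta/m$. If it first fails in passing from $j$ to $j+1$, the error is at most
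$$2j\pi+\frac\delta n\Big(t_j+\sum_{l\ge j}t_l\Big)\le2J\pi+\frac{3t_j\delta}n.$$
The expected error is thus at most
$$2J\pi+\frac\delta m+\frac{12\delta}m\sum_{j<J}\varepsilon t_j\,e^{-2\varepsilon t_j}.$$
The last sum is $O(1)$, because the numbers $\varepsilon t_j$ are at least 1 and consecutive ones differ by a factor of at least two. ∎
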